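\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Katok's Stability Conjecture]
{The Cohomological Equation and Katok's Stability Conjecture for Homogeneous Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katok conjectured that the smooth coboundaries of a homogeneous flow on a compact space form a closed subspace unless the flow projects onto a Liouville flow on a torus. We disprove this with mixing, uniquely ergodic examples. We also prove that the conjecture holds for all ergodic flows and translations on compact quotients of $SL(n,\R)$, $SO(n,1)$ and the complex simple groups, and we find all ergodic exceptions on irreducible compact quotients of products of $PSL(2,\R)$ and $PSL(2,\C)$.
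\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be the derivative along a smooth flow on a compact manifold $M$, or the operator $u\mapsto u\circ F-u$ of a diffeomorphism $F$. A function $f$ is a \emph{smooth coboundary} if the \emph{cohomological equation}
$$Lu=f$$
has a solution in $C^\infty(M)$. The system is \emph{stable} if the smooth coboundaries form a closed subspace of $C^\infty(M)$. By the Hahn--Banach theorem, this means that invariant distributions are the only obstructions to a smooth solution. This paper concerns the following conjecture of Katok, recorded by Flaminio, Forni and Rodriguez Hertz \cite[Section 7]{FFRH}.

\medskip
\noindent\textbf{Conjecture.} \emph{If a homogeneous flow on a compact homogeneous space is not stable, then it projects onto a Liouville linear flow on a torus, and it is stable on the functions with zero average along the fibers of the projection.}
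\medskip

This is distinct from Katok's conjecture on cohomology-free flows. We read it as a statement about ergodic flows, since otherwise a Liouville one-parameter subgroup of $SU(2)\times SU(2)$ is a trivial exception.

There is considerable evidence for the conjecture. Katok--Kononenko \cite{KK} and Wilkinson \cite{Wi} proved stability theorems for accessible partially hyperbolic systems. Flaminio--Forni proved that horocycle flows are stable \cite{FF} and verified the conjecture for nilflows \cite{FF2}. Tanis \cite{T} proved stability of horocycle maps, and Flaminio--Forni--Tanis \cite{FFT} treated the product of a horocycle flow with a flow on a circle. Unipotent flows on larger semisimple groups were studied by Mieczkowski \cite{M}, Ram\'irez \cite{R} and Wang \cite{W}. Tanis--Wang \cite{TW} proved stability of translations by root elements of $SL(n,\R)$ and several other split groups.

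We study arbitrary ergodic flows and translations on irreducible compact quotients of semisimple groups. The critical case is a unipotent motion composed with a commuting rotation. Fourier expansion in the rotation leads to twisted equations $(U+i\theta)u=f$, with $U$ nilpotent and with frequencies $\theta$ that may approach zero very quickly. The estimates of \cite{FFT} degenerate as $\theta\to0$. We show that this degeneration is real in the holomorphic discrete series, which disproves the conjecture. For $SL(2,\C)$, and for the relevant nilpotent elements of $\mathfrak{sl}(n,\R)$, we prove estimates that do not degenerate.

\subsection{Preliminary definitions}

Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factors, $\g$ is its Lie algebra, $\Gamma$ is an irreducible cocompact lattice, and $M=\Gamma\backslash G$. Let $\pi$ be the right regular representation. A \emph{system} is either the flow generated by some $X\in\g$, with $L=X$, or the translation by some $g\in G$, with $L=\pi(g)-1$. A system is ergodic exactly when the subgroup it generates is unbounded, and it is then mixing (see (\ref{decay}) below).

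The system is \emph{partially hyperbolic} if $\Ad g$ (or $\Ad\exp X$) has an eigenvalue off the unit circle. Otherwise it is \emph{quasi-unipotent}, and its Jordan decomposition is
$$X=E+U\qquad\text{or}\qquad g=g_0\exp U.$$
Here $U$ is nilpotent, and $\exp(\R E)$, respectively $g_0^{\Z}$, is dense in a compact abelian group $T$ that centralizes $U$. Ergodicity means that $U\neq0$.

For a character $\chi$ of $T$, let $|\chi|$ be its word length in the dual group. Define $\theta_\chi$ by $d\chi(E)=i\theta_\chi$ for flows, and by $\chi(g_0)=e^{i\theta_\chi}$, $-\pi<\theta_\chi\le\pi$, for translations. On functions that transform under $T$ by $\chi$, the operator $L$ equals $D_{\theta_\chi}$, where
\begin{equation}\label{D}
D_\theta=U+i\theta\qquad\text{or}\qquad D_\theta=e^{i\theta}\pi(\exp U)-1 .
\end{equation}
The system is \emph{Diophantine} if there are $c,b>0$ such that $|\theta_\chi|\ge c|\chi|^{-b}$ for all $\chi\ne1$. This holds whenever $T$ is finite, so in particular for unipotent systems.

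A \emph{triple} $(U,A,V)$ consists of nonzero elements of $\g$ with $[A,U]=2U$, $[A,V]=-2V$ and $[U,V]=A$. By the Jacobson--Morozov theorem, each nonzero nilpotent $U$ belongs to a triple. Given a triple, we put
$$\Theta=U-V,\qquad \eta_\pm=A\pm i(U+V).$$
Then $[\Theta,\eta_\pm]=\pm2i\eta_\pm$ and $[\eta_+,\eta_-]=-4i\Theta$. In a unitary representation $\eta_+^*=-\eta_-$ on smooth vectors, so
\begin{equation}\label{ladder}
\|\eta_+w\|^2-\|\eta_-w\|^2=4n\|w\|^2\qquad\text{if }\Theta w=inw .
\end{equation}

\subsection{Harmonic analysis}

Let $\HH\subset L^2(M)$ be the functions of zero average, and let $\HH^\infty=\HH\cap C^\infty(M)$. Let $\|w\|_s^2$ be the sum of $\|Pw\|^2$ over the monomials $P$ of degree at most $s$ in a basis of $\g$. For an ergodic system, $L$ is injective on $\HH^\infty$. By the open mapping theorem, the system is stable if and only if for every $s$ there are $t$ and $C$ such that
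\begin{equation}\label{apriori}
\|u\|_s\le C\|Lu\|_t\qquad\text{for all }u\in\HH^\infty .
\end{equation}

We use three standard facts. First, $\HH$ has a strong spectral gap (see the introduction of \cite{KeS}). Consequently \cite[Section 3]{KM} there are $C,\delta,r>0$ with
\begin{equation}\label{decay}
|\langle\pi(g)f,h\rangle|\le C\|\Ad g\|^{-\delta}\|f\|_r\|h\|_r\qquad(g\in G,\ f,h\in\HH^\infty).
\end{equation}
Let $S\subset G$ be a connected noncompact simple subgroup. By (\ref{decay}), a tensor power of $\HH$ embeds in a multiple of $L^2(S)$. As $S$ is not amenable, $\HH$ has no almost invariant vectors for $S$. Thus, for a basis $\{Z_j\}$ of its Lie algebra,
\begin{equation}\label{gap}
\|w\|\le C\sum_j\|Z_jw\|\qquad(w\in\HH^\infty).
\end{equation}

Second, let $U$ be nilpotent and let $\xi$ be the self-adjoint operator $-iU$. If $\psi\in C_c^\infty(\R)$, then $\psi(\xi+\theta)$ preserves $\HH^\infty$, and
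\begin{equation}\label{mult}
\|\psi(\xi+\theta)w\|_s\le C_{\psi,s}\|w\|_s\qquad(\theta\in\R).
\end{equation}
Indeed, $\psi(\xi+\theta)$ is the integral of $e^{i\theta\tau}\pi(\exp\tau U)$ against a Schwartz function of $\tau$, and $\Ad\exp\tau U$ is polynomial in $\tau$. In this notation $D_\theta=m(\xi+\theta)$, where $m(x)=ix$ for flows and $m(x)=e^{ix}-1$ for translations.

Third, let $K$ be a maximal compact subgroup of $G$, and fix an irreducible component of $\HH$. If a vector $v$ in that component involves only $K$-types with highest weight of size at most $\rho$, then
\begin{equation}\label{Ktype}
\|v\|_t\le C_t(1+\rho)^t\|v\| .
\end{equation}
This follows from \cite[Lemma 6.3]{N}, since the Laplacian is a linear combination of the Casimir operators of $G$ and $K$.

We fix a cutoff $\zeta\in C_c^\infty(-2,2)$ with $\zeta=1$ on $[-1,1]$. Constants $C$ and orders $t$ may increase from line to line.

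\subsection{Statement of results}

\begin{theorem}\label{counter}
(i) Let $G=PSL(2,\R)^3$, let $(U,A,V)$ be a triple in $\mathfrak{sl}(2,\R)$, and let $\alpha$ be irrational. The flow of $X=(U,\Theta,\alpha\Theta)$ on $M$ is mixing and uniquely ergodic. It is stable if and only if $\alpha$ is not a Liouville number.

(ii) Let $G$ be simple, of Hermitian type and of real rank at least $3$, for example $Sp(6,\R)$. Then $M$ carries a mixing homogeneous flow that is not stable.
\end{theorem}

A mixing flow has no nontrivial linear toral flow as a factor, so the conjecture is false. Its second assertion also fails; see the remark at the end of Section \ref{sdisc}. The next theorem shows that any ergodic counterexample on $M$ must be of the same general kind.

\begin{theorem}\label{dioph}
Every partially hyperbolic system on $M$ is stable, and so is every ergodic quasi-unipotent system that is Diophantine. In particular, all unipotent flows and translations on $M$ are stable.
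\end{theorem}

The partially hyperbolic case is essentially known \cite{KK,KaS,Wi} and is included for completeness. For many groups the Diophantine condition can be dropped, and the conjecture is true.

\begin{theorem}\label{true}
Suppose that $\g$ is $\mathfrak{sl}(n,\R)$, $\mathfrak{sl}(n,\mathbb H)$, $\mathfrak{so}(n,1)$ or a complex semisimple Lie algebra. Then every ergodic homogeneous flow and every ergodic translation on $M$ is stable.
\end{theorem}

\begin{theorem}\label{class}
Let $G$ be a product of copies of $PSL(2,\R)$ and $PSL(2,\C)$. An ergodic system on $M$ fails to be stable if and only if it is quasi-unipotent, it is not Diophantine, and $U$ has zero component in every complex factor.
\end{theorem}

For example, when $G=PSL(2,\R)^2$ the flow of $(U,\Theta)$ is stable, but its time-$\tau$ map fails to be stable exactly when $\tau/\pi$ is a Liouville number. We do not classify the non-Diophantine systems for groups outside Theorems \ref{true} and \ref{class}.

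The idea behind Theorem \ref{true} is taken from Tanis \cite{T}. In a model where the motion is a translation, he subtracts explicit coboundaries to remove finitely many Taylor coefficients at infinity. The remainder decays quickly, so its transfer function can be estimated by summing along the half-orbit that leaves the origin. We use this scheme twice, at a point of the Riemann sphere and along an invariant hyperplane of a linear flow. The new difficulty is that the recursion for the Taylor coefficients of the solution divides by $\theta$. We bound these coefficients by using directions transverse to the orbits. The models of $SL(2,\R)$ are one-dimensional and have no such direction, and the counterexamples come from them.

\section{Twisted cohomological equation for nilpotent elements}

In this section $U\neq0$ is nilpotent, $(U,A,V)$ is a triple, and $|\theta|\le\pi$ in the case of translations. Call $U$ \emph{uniform} if for each $k\geq 1$ there are $t,C$ such that
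\begin{equation}\label{unif}
\|w\|\le C(1+|\theta|)^t\|(U+i\theta)^kw\|_t\qquad(\theta\in\R,\ w\in\HH^\infty).
\end{equation}
Put $\omega(\theta)=1+|\theta|$ if $U$ is uniform or $\theta=0$, and put $\omega(\theta)=1+|\theta|+|\theta|^{-1}$ otherwise. We will prove the following estimate.

\begin{theorem}\label{twist}
For each $s$ there are $t,C$, independent of $\theta$, such that
$$\|u\|_s\le C\omega(\theta)^t\|D_\theta u\|_t\qquad(u\in\HH^\infty).$$
\end{theorem}

\subsection{Proof of Theorem \ref{twist}}

The first two lemmas are variants of estimates in \cite{FFT} and \cite{FF}, respectively. We give direct proofs, because we need powers of $D_\theta$ and arbitrary finite covers of $PSL(2,\R)$. Let $\mu_{f,h}$ be the spectral measure of $\xi$ for a pair of vectors $f,h$, and let $\mu_f=\mu_{f,f}$.

\begin{lemma}\label{away}
Let $0<r\le1$, $w\in\HH^\infty$ and $f=D_\theta^kw$. Let $J$ be the union of the intervals $[x_0-r,x_0+r]$ over the zeros $x_0$ of $m(\cdot+\theta)$ with $|x_0|\ge2r$. Then
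$$\mu_w(J)\le C_kr^{-2k}\|f\|_{2k+1}^2 .$$
\end{lemma}

\begin{proof}
Conjugation by $\pi(\exp\tau A)$ multiplies $\xi$ by $e^{2\tau}$. Differentiating at $\tau=0$ gives the identity of distributions
$$2\partial_x(x\mu_{f,h})=\mu_{Af,h}+\mu_{f,Ah}.$$
By iteration, the spectral measure of any smooth vector $h$ has a smooth density $\rho_h$ on $\R\setminus\{0\}$, and
$$\int_{x\neq0}|x^j\rho_h^{(j)}(x)|\,dx\le C_j\|h\|_j^2 .$$
Let $I$ be one of the intervals forming $J$. The function $\rho_f=|m(\cdot+\theta)|^{2k}\rho_w$ vanishes to order $2k$ at the center of $I$. By Taylor's formula,
$$\mu_w(I)\le Cr\sup_I|\rho_f^{(2k)}|\le C\int_I|\rho_f^{(2k)}|+Cr\int_I|\rho_f^{(2k+1)}| .$$
The intervals are disjoint and lie in $\{|x|\ge r\}$, so summing over them proves the lemma.
\end{proof}

\begin{lemma}\label{zero}
For $w\in\HH^\infty$ and $k\geq1$ we have $\|w\|\le C_k\|U^kw\|_{2k+1}$.
\end{lemma}

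\begin{proof}
Let $\|\cdot\|'_s$ be the Sobolev norm built from $U,A,V$ alone, and let $f=Uw$. It suffices to prove $\|w\|'_s\le C\|f\|'_{s+2}$ for $s\ge1$, and then iterate.

As in \cite{Bu}, we use the Casimir operator of the triple, normalized as $Z=(A+1)^2+4VU$. It is essentially self-adjoint, and its spectral projections commute with the subgroup generated by the triple \cite{NS}. Put $B_j=Z-(A+2j+1)^2$. Since $VA=(A+2)V$,
$$B_jV^jw=4V^{j+1}f\qquad(j\ge0).$$
In the joint spectral decomposition $Z=z$, $A=ia$, the operator $B_j$ is multiplication by
$$z-b^2+a^2-2iab,\qquad b=2j+1 .$$
The modulus of this number is at least $2|a|$. It is at least $1/2$ when $|z-b^2|\ge1$, as one sees by separating the cases $a^2\le1/2$ and $a^2>1/2$. Let $\Pi_j$ be the spectral projection onto $\{|z-b^2|<1\}$. For $l,j\geq0$ we get
\begin{equation}\label{two}
\|A^{l+1}V^jw\|\le2\|A^lV^{j+1}f\|,\qquad \|(1-\Pi_j)V^jw\|\le8\|V^{j+1}f\| .
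\end{equation}
The $\Pi_j$ are mutually orthogonal. So for $j\ge1$, the second inequality at $j\pm1$ gives
$$\|\Pi_jV^jw\|^2\le\|\Pi_jV^{j+1}w\|\,\|\Pi_jV^{j-1}w\|\le64\|V^{j+2}f\|\,\|V^jf\| .$$
We have now bounded $A^lV^jw$ for $l+j\geq1$. A monomial $A^lV^jU^pw$ with $p\ge1$ is a derivative of $f$. Finally, (\ref{gap}) bounds $w$ itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
We first show that for every $k$ there are $t,C$ with
\begin{equation}\label{hardy}
\|w\|\le C\omega(\theta)^t\|D_\theta^kw\|_t .
\end{equation}
Consider flows. If $U$ is uniform, this is (\ref{unif}), and if $\theta=0$, it is Lemma \ref{zero}. Otherwise apply Lemma \ref{away} with $r=\min(1,|\theta|/2)$, and use $|x+\theta|\ge r$ outside $J$.

For translations, apply Lemma \ref{away} with $r=1$. It covers every zero of $m(\cdot+\theta)$ except $-\theta$, and $|m|$ is bounded below at distance at least $1$ from its zeros. It remains to bound $w'=\zeta(\xi+\theta)w$. We have
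$$(U+i\theta)^kw'=\psi(\xi+\theta)D_\theta^kw,\qquad \psi(x)=\zeta(x)\Big(\frac{ix}{e^{ix}-1}\Big)^k .$$
So the case of flows and (\ref{mult}) complete the proof of (\ref{hardy}).

Now choose $k$ so that $(\ad U)^k$ annihilates all elements $P$ of degree at most $s$ in the enveloping algebra of $\g$. For flows,
\begin{equation}\label{comm}
D_\theta^kP=\sum_{j=0}^{k-1}\binom kj\big((\ad U)^jP\big)D_\theta^{k-j}.
\end{equation}
For translations, the same formula holds with $(\ad U)^j$ replaced by $\beta^{k-j}(\beta-1)^j$, where $\beta=\Ad\exp U$. This follows from $D_\theta P=(\beta P)D_\theta+(\beta-1)P$. Every term in (\ref{comm}) ends with a factor $D_\theta$. Applying (\ref{hardy}) to $w=Pu$ therefore proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{dioph}}

The partially hyperbolic case is in Appendix \ref{app}. The rest is contained in the next proposition.

\begin{proposition}\label{glue}
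An ergodic quasi-unipotent system is stable if it is Diophantine or if $U$ is uniform.
\end{proposition}

\begin{proof}
Under either hypothesis, $\omega(\theta_\chi)$ is bounded by a polynomial in $|\chi|$. Expand $u\in\HH^\infty$ and $f=Lu$ in characters of $T$, so that $D_{\theta_\chi}u_\chi=f_\chi$. Integration by parts on $T$ gives $\|f_\chi\|_t\le C(1+|\chi|)^{-2j}\|f\|_{t+2j}$ for every $j$. Apply Theorem \ref{twist} to each $u_\chi$, take $j$ large, and sum over $\chi$. This gives (\ref{apriori}).
\end{proof}

\section{Twisted equation for the principal and complementary series of $SL(2,\C)$}

Here we prove our first criterion for uniformity.

\begin{theorem}\label{complex}
Let $\s\subset\g$ be a subalgebra isomorphic to $\mathfrak{sl}(2,\C)$. Suppose that the nilpotent element $U$ equals $U'+U''$, where $U'\in\s$ is nonzero and nilpotent, and $[U'',\s]=0$. Then $U$ is uniform.
\end{theorem}

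We recall the models; see \cite[Chapters II and XVI]{Kn}. A nontrivial irreducible unitary representation of $SL(2,\C)$ has parameters $(\sigma,\ell)$. In the principal series, $\Re\sigma=2$ and $\ell\in\Z$. In the complementary series, $2<\sigma<4$ and $\ell=0$. The space $\mathcal V$ of smooth vectors consists of the $w\in C^\infty(\C)$ for which
$$w^\vee(z)=|z|^{-\sigma}(z/|z|)^{-\ell}w(-1/z)$$
extends smoothly to $z=0$. All nonzero nilpotent elements are conjugate, so we may assume that $U'$ acts as $\partial_x$, where $z=x+iy$. Put
$$R=1+|\Im\sigma|+|\ell|,\qquad |w|_s=\|w\|_{C^s(|z|\le2)}+\|w^\vee\|_{C^s(|z|\le2)} .$$
Constants in this section do not depend on $\sigma$, $\ell$ or $\theta$.

\begin{proposition}\label{model}
For each $s$ there are $t,C$ such that
$$|w|_s\le C(R+|\theta|)^t\,|(\partial_x+i\theta)w|_t\qquad(w\in\mathcal V,\ \theta\in\R).$$
\end{proposition}

\subsection{Distributions at infinity}

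Write $z=re^{i\phi}$. Let $\mathcal J_n$ be the span of the functions $r^{-\sigma-n}e^{i(k-\ell)\phi}$ with $|k|\le n$ and $k\equiv n \pmod 2$. For $h\in\mathcal J_n$, let $[h]$ be the largest modulus of its coefficients. The Taylor series of $w^\vee$ at $0$ gives an expansion $w\sim\sum_{n\ge0} w_n$ at infinity, with $w_n\in\mathcal J_n$, $[w_n]\le C_n|w|_n$, and
\begin{equation}\label{taylor}
\Big|w(z)-\sum_{j\le n}w_j(z)\Big|\le C_n|w|_{n+1}\,r^{-\Re\sigma-n-1}\qquad(z\ne0).
\end{equation}
For $r\ge1$ this is Taylor's formula, and for $r\le1$ each term satisfies the bound separately. The coefficients of the $w_n$ correspond to the distributions at infinity in \cite{T}.

Since $\partial_x\mathcal J_{n-1}\subset\mathcal J_n$, the expansion of $f=(\partial_x+i\theta)w$ is given by
\begin{equation}\label{rec}
f_n=i\theta w_n+\partial_xw_{n-1},\qquad w_{-1}=0 .
\end{equation}
The next lemma allows us to bound $w_n$ without dividing by $\theta$.

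\begin{lemma}\label{inj}
Let $h\in\mathcal J_n$ and $\epsilon\in\{1,-1\}$. Suppose that
$$\Big|\int_\R h(x+iy)e^{i\epsilon x}\,dx\Big|\le|y|^{-\Re\sigma-n}\qquad\text{for all }y\ne0 .$$
Then $[h]\le C_nR^4$.
\end{lemma}

\begin{proof}
Put $\alpha=4-\sigma$, so that $0<\Re\alpha\le2$, and let
$$q=y^{n+4}h=r^\alpha\sum_{|k+\ell|\le2n+4}c_ke^{ik\phi}.$$
This is a tempered distribution on $\R^2$. Away from the origin, its Fourier transform is given in polar coordinates $(\rho,\varphi)$ by
$$\hat q=\rho^{-\alpha-2}\sum_k\gamma_kc_ke^{ik\varphi},\qquad
\gamma_k=\pi2^{\alpha+2}i^{-|k|}\,\frac{\Gamma\big((|k|+\alpha+2)/2\big)}{\Gamma\big((|k|-\alpha)/2\big)} .$$
This is \cite[Chapter IV, Theorem 4.1]{SW}, continued analytically in $\alpha$. Let $|k|\ge3$ and $a=(|k|-\alpha)/2$, so that $\Re a\ge1/2$. In the principal series, the quotient of Gamma functions has modulus $|a(a+1)(a+2)|$. In the complementary series, it is at least $\Gamma(a+1)/\Gamma(a)=a$. Thus $|\gamma_k|\ge1$ for $|k|\ge3$.

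For $\beta\in C_c^\infty(-1,1)$ and $p\ne0$ we have
$$\int\hat q(p,p')\beta(p')\,dp'=\iint q(x+iy)e^{-ipx}\hat\beta(y)\,dx\,dy .$$
Indeed, the right side converges absolutely, because $\int|q|\,dx\le C[h]\,|y|^{\Re\alpha+1}$. Both sides are continuous in $p\neq0$, and they agree as distributions. At $p=-\epsilon$, the hypothesis gives
$$\Big|\int\hat q(-\epsilon,p')\beta(p')\,dp'\Big|\le\int|y|^{\Re\alpha}|\hat\beta(y)|\,dy\le C\|\beta\|_{C^4}.$$
Regard $\rho$ and $\varphi$ as functions of $p'$ on the segment $\{-\epsilon\}\times(-1,1)$. The functions $e^{ij\varphi}$, $|j|\le2n+4$, are linearly independent there. Choose a dual family $\beta_j\in C_c^\infty(-1,1)$, depending only on $n$ and $\epsilon$. Taking $\beta=\rho^{\alpha+2}e^{i\ell\varphi}\beta_{k+\ell}$ gives $|\gamma_kc_k|\le CR^4$. Hence $|c_k|\le CR^4$ for $|k|\ge3$.

If an index $|k|\le2$ occurs in the sum, then all its indices are bounded in terms of $n$. The function $\sum c_ke^{ik\phi}$ is divisible by $\sin^4\phi$. A trigonometric polynomial of degree at most $2$ is determined by its derivatives of order at most $3$ at $0$ and $\pi$. So the coefficients with $|k|\le2$ are bounded by a constant times the largest of the others. Finally, multiplication by $\sin^{n+4}\phi$ is injective on trigonometric polynomials of degree at most $n$. Applying this to $e^{i\ell\phi}h(e^{i\phi})$ gives $[h]\le C_n\max|c_k|$.
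\end{proof}

\begin{lemma}\label{jets}
If $w\in\mathcal V$ and $f=(\partial_x+i\theta)w$, then $[w_n]\le C_nR^4|f|_{n+1}$.
\end{lemma}

\begin{proof}
By continuity in $\theta$, with $w$ fixed, we may assume $\theta\ne0$. By (\ref{rec}), on $\C\setminus\{0\}$ we have
$$(\partial_x+i\theta)\Big(w-\sum_{j<n}w_j\Big)=i\theta w_n+\Big(f-\sum_{j\le n}f_j\Big).$$
Multiply by $e^{i\theta x}$ and integrate along a horizontal line at height $y\neq0$. The left side integrates to zero. So (\ref{taylor}), applied to $f$, gives
$$|\theta|\,\Big|\int w_n(x+iy)e^{i\theta x}\,dx\Big|\le C|f|_{n+1}|y|^{-\Re\sigma-n}.$$
Replace $(x,y)$ by $(x,y)/|\theta|$. Since $w_n$ is homogeneous of degree $-\sigma-n$, the total power of $|\theta|$ on each side becomes $|\theta|^{\Re\sigma+n}$. It cancels, and Lemma \ref{inj} applies with $\epsilon=\operatorname{sgn}\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{complex}}

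\begin{proof}[Proof of Proposition \ref{model}]
Let $f=(\partial_x+i\theta)w$ and $n=2s+4$. Write $\Lambda$ for any quantity of the form $C(R+|\theta|)^t|f|_t$, with $C,t$ depending only on $s$. Set
$$w^\sharp=(1-\zeta(r))\sum_{j<n}w_j,\qquad w^\flat=w-w^\sharp,\qquad f^\flat=(\partial_x+i\theta)w^\flat .$$
These functions lie in $\mathcal V$, and Lemma \ref{jets} gives $|w^\sharp|_{n+s+1}\le\Lambda$. In the chart at infinity, $\partial_x$ is a first order operator with polynomial coefficients of size $O(R)$. Hence $|f^\flat|_{n+s}\le\Lambda$. By (\ref{rec}), $(f^\flat)^\vee$ vanishes to order $n$ at $0$. Therefore
$$|\partial^\beta f^\flat(z)|\le\Lambda(1+|z|)^{-n-2}\qquad(|\beta|\le s).$$
Since $w^\flat$ tends to zero at infinity,
$$w^\flat(z)=-\int_0^\infty e^{i\theta\tau}f^\flat(z+\tau)\,d\tau=\int_{-\infty}^0e^{i\theta\tau}f^\flat(z+\tau)\,d\tau .$$
Using the first formula for $x\ge0$ and the second for $x\le0$, we get
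$$|\partial^\beta w^\flat(z)|\le\Lambda(1+|z|)^{-n-1}\qquad(|\beta|\le s).$$
By the chain rule and $\Re\sigma<4$, the derivatives of $(w^\flat)^\vee$ of order at most $s$ are bounded on $0<|z|\le2$ by $\Lambda|z|^{n+1-4-2s}=\Lambda|z|$. Thus $|w^\flat|_s\le\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
The algebra $\s$ and the element $U''$ define a unitary representation of $SL(2,\C)\times\R$ on $\HH$. Decompose it as a direct integral of irreducible representations. In each of them $U''$ is a scalar $ic$. As $SL(2,\C)$ has no almost invariant vectors, its trivial representation does not occur, and the complementary parameters satisfy $\sigma\le\sigma_0$ for some $\sigma_0<4$.

In the principal series, the Hilbert norm is the $L^2(SU(2))$ norm in the compact picture. In the complementary series, with $\nu=\sigma/2-1$, the squared norm on spherical harmonics of degree $d$ is the squared $L^2$ norm times $\prod_{j=1}^d(j-\nu)/(j+\nu)$. This factor lies between $C_{\sigma_0}^{-1}(1+d)^{-2}$ and $1$. Sobolev embedding on $SU(2)$ therefore gives, in both series,
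$$\|w\|\le C|w|_0,\qquad |f|_t\le CR^t\|f\|_{\s,t+3},$$
where the last norm uses derivatives in $\s$ only. Applying Proposition \ref{model} $k$ times, with twist $\theta+c$, we obtain in each component
$$\|w\|\le C(R+|c|+|\theta|)^t\|(U+i\theta)^kw\|_{\s,t}.$$
One of the two Casimir operators of $\s$, suitably normalized, acts by $(\sigma-2+\ell)^2$, and $R^2\le C(1+|\sigma-2+\ell|^2)$. So the powers of $R$ are absorbed by derivatives in $\s$, and those of $|c|$ by powers of $U''$. Squaring and integrating over the components gives (\ref{unif}).
\end{proof}

\section{Cohomological equation for $SL(n,\R)$}

Our second criterion for uniformity is the following.

\begin{theorem}\label{real}
Let $\g=\mathfrak{sl}(n,\R)$. If a nilpotent matrix $U\neq0$ has at least two Jordan blocks of size one, then $U$ is uniform.
\end{theorem}

As in \cite{W,TW}, we restrict to a subgroup whose representations have explicit models. In our models $U$ is a linear vector field plus a constant.

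\subsection{Linear vector fields}

For a Schwartz function $w$ on $\R^d$, we now write
$$|w|_s=\max_{|\alpha|+|\beta|\le s}\sup|x^\alpha\partial^\beta w| .$$
The \emph{degree} of the operator $x^\alpha\partial^\beta$ is $|\alpha|+|\beta|$.

\begin{proposition}\label{linear}
Let $N$ be the vector field on $\R^d$ defined by a nonzero nilpotent matrix. For each $s$ there are $t,C$ such that, for all Schwartz functions $w$ and all $\theta\in\R$,
$$|w|_s\le C(1+|\theta|)^t|(N+i\theta)w|_t .$$
\end{proposition}

\begin{proof}
Put $D=N+i\theta$ and $f=Dw$. Call a function \emph{controlled} if each of its Schwartz seminorms has a bound $C(1+|\theta|)^t|f|_t$. Choose linear coordinates with $Nx_1=0$ and $Nx_2=x_1$. Then
$$N=N'+x_1\partial_e,$$
where $N'$ is a nilpotent linear vector field in $x_2,\dots,x_d$, and $e$ is a vector in $\{x_1=0\}$. We argue by induction on $d$. When $d=2$ only the first case below occurs.

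\emph{Case 1: $N'=0$.} After a partial Fourier transform in the direction $e$, the operator $D$ is multiplication by $ip$, where $p=x_1y+\theta$. Write $x_1=a+b$ and $y=a-b$, so that $p=a^2-b^2+\theta$. If $\theta\ge0$, then $p$ has two real roots as a polynomial in $b$, for every $a$. If $\theta<0$, the same holds with $a$ and $b$ exchanged. Up to sign, a smooth function $v$ is then a divided difference of order $2k$ of $p^kv$ in that variable, with nodes at the given point and at the $2k$ roots of $p^k$. Hence
$$\sup|v|\le C_k|p^kv|_{2k}.$$
Take $v=Pw$, where $P$ has degree at most $s$, and take $k=s+1$. Commutation with $p$ lowers the order of a differential operator, so $(\ad p)^kP=0$. As in (\ref{comm}), $p^kP=Qp$, where $Q$ is a differential operator with coefficients polynomial in the coordinates and in $\theta$. This proves the estimate.

\emph{Case 2: $N'\ne0$.} Let $w_j$ and $f_j$ be the restrictions of $\partial_1^jw$ and $\partial_1^jf$ to $\{x_1=0\}$. Then
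$$(N'+i\theta)w_j=f_j-j\partial_ew_{j-1}.$$
By the induction hypothesis, $w_0,w_1,\dots$ are successively controlled. The derivation $\ad N$ is nilpotent on the operators of degree at most $2s$. Choose $k$ so that $(\ad N)^k$ annihilates them, and put $n=s+k$. Define a Schwartz function $v$ by
$$x_1^nv=w-\zeta(x_1)\sum_{j<n}\frac{x_1^j}{j!}w_j .$$
The subtracted function is controlled. So $x_1^nDv=D(x_1^nv)$ is controlled, and by Taylor's formula $Dv$ is controlled.

Let $\Phi_\tau$ be the flow of $N$. If $h$ is a Schwartz function and $x_1\neq0$, then for either sign
$$h(x)=(\mp1)^k\int_0^\infty\frac{\tau^{k-1}}{(k-1)!}e^{\pm i\theta\tau}(D^kh)(\Phi_{\pm\tau}x)\,d\tau .$$
The second coordinate of $\Phi_{\pm\tau}x$ is $x_2\pm\tau x_1$. Choose the sign that makes its modulus at least $\tau|x_1|$. Then
\begin{equation}\label{half}
\sup|x_1^kh|\le C|D^kh|_{k+1}.
\end{equation}
If $P$ has degree at most $s$, then $Px_1^n=x_1^kP'$ with $P'$ of degree at most $2s$. By (\ref{comm}), with $N$ in place of $U$, the function $D^kP'v$ is controlled. Now (\ref{half}) with $h=P'v$ bounds $P(x_1^nv)$, and hence $Pw$.
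\end{proof}

\subsection{Proof of Theorem \ref{real}}

Put $d=n-2$. Index a basis of $\R^n$ by $0,\dots,d+1$ so that $U=\sum_{j,l=1}^dU_{jl}E_{jl}$, where the $E_{jl}$ are the elementary matrices. The elements
$$P_j=E_{0j},\qquad Q_j=E_{j,d+1}\quad(1\le j\le d),\qquad Y=E_{0,d+1}$$
span a Heisenberg algebra normalized by $U$. Decompose $\HH$ into irreducible representations of the nilpotent group generated by this algebra and $U$. By the Stone--von Neumann theorem, a component in which $Y=iy\ne0$ is realized on $L^2(\R^d)$ by
$$P_j=|y|^{1/2}\partial_j,\qquad Q_j=i\operatorname{sgn}(y)|y|^{1/2}x_j,\qquad U=N+ic,$$
where $N=\sum U_{jl}x_j\partial_l$ and $c\in\R$. Indeed, $N$ and $U$ have the same commutators with the Heisenberg algebra, so their one-parameter groups differ by a character. The smooth vectors are the Schwartz functions.

Fix $k$ and let $f=(U+i\theta)^kw$. Iterating Proposition \ref{linear} and passing to $L^2$ seminorms, we find an integer $p\geq1$ such that, in each of these components,
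$$\|w\|\le C(1+|\theta|)^p(1+|c|)^p\sum_{|\alpha|+|\beta|\le p}\|x^\alpha\partial^\beta f\| .$$
Multiplying by $|y|^{2p}$ gives
$$\|Y^{2p}w\|\le C(1+|\theta|)^p(|y|+|yc|)^p(1+|y|)^p\sum_{|\alpha|+|\beta|\le p}\|Q^\alpha P^\beta f\| .$$
The scalar $yc$ is the value of $\sum U_{jl}Q_jP_l-YU$. So the factors involving $y$ and $c$ are absorbed by further derivatives. Components with $y=0$ contribute nothing to $Y^{2p}w$. Integration over the components yields
\begin{equation}\label{weight}
\|Y^{2p}w\|\le C(1+|\theta|)^t\|f\|_t\qquad(w\in\HH^\infty).
\end{equation}

It remains to remove the factor $Y^{2p}$. Let $S$ be the subgroup generated by the triple $(Y,E_{00}-E_{d+1,d+1},E_{d+1,0})$, and form $\Theta$ and $\eta_\pm$ from this triple. The group $S$ centralizes $U$. Applying (\ref{weight}) to $\pi(h)^{-1}w$, for a fixed $h\in S$, shows that it also holds for $(\Ad(h)Y)^{2p}$. The complex span of these elements is finite dimensional and $S$-invariant, so it is invariant under $SL(2,\C)$. It contains $\eta_\pm^{2p}$, because $\eta_\pm$ are nilpotent and hence conjugate to $Y$. Thus (\ref{weight}) holds with $\eta_\pm$ in place of $Y$.

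The eigenvalues of $\Theta$ form a discrete set, since $G$ has finite center. Suppose that $\Theta v=ijv$. If $j>0$, then (\ref{ladder}) gives $\|v\|\le C\|\eta_+v\|$. If $j=0$, then $\|\eta_+v\|=\|\eta_-v\|$, and the same inequality follows from (\ref{gap}). By iteration, $\|v\|\le C\|\eta_+^{2p}v\|$ for $j\ge0$. Symmetrically, $\|v\|\le C\|\eta_-^{2p}v\|$ for $j\le0$. The eigenspaces of $\Theta$ are orthogonal, so
$$\|w\|\le C\big(\|\eta_+^{2p}w\|+\|\eta_-^{2p}w\|\big).$$
This proves (\ref{unif}). \qed

\subsection{Proof of Theorem \ref{true}}

By Theorem \ref{dioph}, we may assume that the system is quasi-unipotent and that $T$ is infinite. By Proposition \ref{glue}, it suffices to show that $U$ is uniform.

Suppose first that $\g=\mathfrak{sl}(n,\R)$. Choose $E'\ne0$ in the Lie algebra of $T$. It is a semisimple matrix with imaginary eigenvalues, and it commutes with $U$. Hence $U$ preserves the splitting $\R^n=\ker E'\oplus W$, where $W\neq0$ is the image of $E'$. On $W$, the matrix $U$ commutes with the complex structure $E'(-E'^2)^{-1/2}$. If $U|_W=0$, then Theorem \ref{real} applies, because $\dim W\ge2$. Otherwise, the complex Jacobson--Morozov theorem places $U'=U|_W$ in a copy of $\mathfrak{sl}(2,\C)$ acting on $W$. This copy commutes with $U''=U|_{\ker E'}$, so Theorem \ref{complex} applies.

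In the remaining cases $U$ itself lies in a copy of $\mathfrak{sl}(2,\C)$, and Theorem \ref{complex} applies with $U''=0$. For complex $\g$, this is the Jacobson--Morozov theorem. For $\mathfrak{sl}(n,\mathbb H)$, the Jordan form of $U$ lies in $\mathfrak{sl}(n,\C)$. For $\mathfrak{so}(n,1)$ with $n\ge3$, $U$ is conjugate to an infinitesimal translation of the boundary $\R^{n-1}$. The direction of translation lies in a plane, whose conformal algebra is $\mathfrak{so}(3,1)\cong\mathfrak{sl}(2,\C)$. Finally, $\mathfrak{so}(2,1)\cong\mathfrak{sl}(2,\R)$ was treated above. \qed

\section{Failure of stability in the discrete series}\label{sdisc}

All our counterexamples come from the following criterion.

\begin{theorem}\label{fail}
Consider an ergodic quasi-unipotent system, a triple $(U,A,V)$ for its nilpotent part, and an integer $\kappa\ge2$. Suppose that there are unit vectors $v_n\in\HH^\infty$, transforming under $T$ by characters $\chi_n$, such that
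$$\Theta v_n=i\kappa v_n,\qquad\eta_-v_n=0,\qquad\theta_{\chi_n}>0,$$
and $\theta_{\chi_n}\|v_n\|_t\to0$ for every $t$. Then the system is not stable.
\end{theorem}

\begin{proof}
Write $\theta=\theta_{\chi_n}$. It tends to zero, so we may assume $\theta<1$. Under the subgroup generated by the triple, $v_n$ generates the discrete series representation of lowest weight $\kappa$. The Fourier transform of the upper half-plane model realizes this representation on $L^2(\R^+,x^{\kappa-1}dx)$, with
$$U=ix,\qquad A=2x\partial_x+\kappa,\qquad V=i(x\partial_x^2+\kappa\partial_x),\qquad v_n=c_\kappa e^{-x}.$$
Since $\theta>0$, there is $\psi_n\in C_c^\infty(\R)$ that equals $\zeta(x)/m(x+\theta)$ for $x\ge0$. Put $u_n=\psi_n(\xi)v_n$. This vector lies in $\HH^\infty$ by (\ref{mult}). It transforms by $\chi_n$, because $T$ centralizes $U$. The spectral measure of $v_n$ is carried by $\R^+$, so $Lu_n=\zeta(\xi)v_n$. By (\ref{mult}),
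\begin{equation}\label{upper}
\|Lu_n\|_t\le C_t\|v_n\|_t .
\end{equation}

On the interval $(0,1)$ we have
$$u_n(x)=\frac{c_\kappa e^{\theta}}{i(x+\theta)}+r_n(x),$$
where each derivative of $r_n$ is bounded uniformly in $n$. By homogeneity,
$$V^\kappa\frac1{x+\theta}=\theta^{-1-\kappa}h(x/\theta),\qquad h=V^\kappa\frac1{1+x}.$$
Since $Vx^j=ij(j-1+\kappa)x^{j-1}$, we have $h(0)\ne0$. Integrating over $(0,\theta)$ against $x^{\kappa-1}dx$ gives $\|V^\kappa u_n\|\ge c\,\theta^{-1-\kappa/2}-C$, with $c>0$. Together with (\ref{upper}), this shows that $\|Lu_n\|_t/\|u_n\|_\kappa\to0$ for every $t$. So (\ref{apriori}) fails for $s=\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{class}}

If one of the three conditions fails, the system is stable by Theorem \ref{dioph}, or by Theorem \ref{complex} and Proposition \ref{glue}. Assume that all three hold. Write $G=G_I\times G'$, where $I$ indexes the factors in which $U$ has a nonzero component $U_j$. These factors are real. Choose triples $(U_j,A_j,V_j)$ for $j\in I$, and let $(U,A,V)$ be their sum.

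The centralizer of $U_j$ in $PSL(2,\R)$ has no nontrivial compact subgroup. So $T$ lies in a maximal torus $T'$ of a maximal compact subgroup $K'$ of $G'$. As $T$ is infinite, $G'$ is nontrivial. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{hybrid}
There is a nonzero $K'$-invariant $v\in\HH^\infty$ such that $\Theta_jv=4iv$ and $\eta_{j,-}v=0$ for all $j\in I$.
\end{lemma}

After projecting, we may assume that $v$ lies in an irreducible component $\bigotimes_j\HH_j$ of $\HH$. For $j\in I$, the space $\HH_j$ has a lowest weight vector of weight $4$. For $j\notin I$, it is spherical, and it is nontrivial by (\ref{decay}). A nontrivial irreducible spherical unitary representation of $PSL(2,\R)$ or $PSL(2,\C)$ contains every irreducible representation of a maximal compact subgroup.

Each character $\chi$ of $T$ extends to a character of $T'$ of size $O(1+|\chi|)$. For $j\notin I$, take a vector of the corresponding weight in the smallest $K$-type of $\HH_j$ containing that weight. For $j\in I$, take the lowest weight vector. Their normalized tensor product $v_\chi$ transforms by $\chi$, and by (\ref{Ktype}) it satisfies
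$$\Theta v_\chi=4i|I|v_\chi,\qquad\eta_-v_\chi=0,\qquad\|v_\chi\|_t\le C_t(1+|\chi|)^t .$$
Since the system is not Diophantine, there are characters with $0<|\theta_{\chi_n}|\le n^{-1}(1+|\chi_n|)^{-n}$. Replacing $\chi_n$ by its inverse if necessary, we have $\theta_{\chi_n}>0$. Theorem \ref{fail} applies with $\kappa=4|I|$. \qed

\subsection{Proof of Theorem \ref{counter}}

(i) The flow is mixing by (\ref{decay}). The group $T$ is a two-dimensional torus, and the $\theta_\chi$ are the numbers $2(p+q\alpha)$ with $p,q\in\Z$. So the assertion about stability is a case of Theorem \ref{class}.

The flow of $(U,0,0)$ is the horospherical flow of the mixing translation by $\exp(A,0,0)$, so it is uniquely ergodic \cite{Bo}. Let $\mu$ be a probability measure invariant under the flow of $X$. Its average over $T$ is invariant under $(U,0,0)$, and hence is Haar measure. Haar measure is ergodic for $X$, and all $T$-translates of $\mu$ are $X$-invariant. By extremality, $\mu$ is Haar measure.

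(ii) Write $\g_\C=\mathfrak p^-\oplus\mathfrak k_\C\oplus\mathfrak p^+$. Harish-Chandra's strongly orthogonal roots give three commuting triples $(U_j,A_j,V_j)$, conjugate under $K$, with $\Theta_j\in\mathfrak k$ and $\eta_{j,\pm}\in\mathfrak p^\pm$. Classical Poincar\'e series give a nonzero $\Gamma$-invariant holomorphic section of a high even power of the canonical bundle of $G/K$. Its lift is a function $v\in\HH^\infty$ with $\mathfrak p^-v=0$ that transforms under $K$ by a character. In particular $\Theta_jv=i\kappa v$ for $j=1,2,3$, where $\kappa$ is a positive even integer. After projecting, we may assume that $v$ lies in an irreducible component.

Let
$$X=U_1+\Theta_2-\alpha\Theta_3,\qquad\alpha=1-\sum_{j\ge1}10^{-j!}.$$
This flow is mixing by (\ref{decay}). The positive integers $b_n=10^{n!}$ and $a_n=b_n(1-\sum_{j\le n}10^{-j!})$ satisfy $0<a_n-\alpha b_n\le2b_n^{-n}$. The vector
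$$\eta_{2,+}^{\kappa(a_n-1)/2}\,\eta_{3,+}^{\kappa(b_n-1)/2}\,v$$
is nonzero by (\ref{ladder}). Let $v_n$ be its normalization. It is a lowest weight vector of weight $\kappa$ for the first triple. It is also an eigenvector of $\Theta_2-\alpha\Theta_3$, with eigenvalue $i\kappa(a_n-\alpha b_n)$. Its $K$-types have size $O(b_n)$, so $\|v_n\|_t\le C_tb_n^t$ by (\ref{Ktype}). Theorem \ref{fail} applies. \qed

\medskip
\noindent\emph{Remark.} The proof of Theorem \ref{fail} does not use that $G$ is semisimple. Consider the product of a horocycle flow on a compact quotient of $PSL(2,\R)$ with a Liouville linear flow on $\R^2/\Z^2$. Take $v_n=v\otimes\chi_n$, where $v$ is a fixed lowest weight vector of weight $4$, and the $\chi_n$ are characters of the torus with $0<\theta_{\chi_n}\le(1+|\chi_n|)^{-n}$. The resulting $u_n$ have zero average along the fibers over the torus. On such functions $L$ is injective, because the horocycle flow is mixing. So its range on these functions is not closed, and the second assertion of the conjecture fails as well.

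\appendix
\section{}\label{app}

\subsection{The partially hyperbolic case of Theorem \ref{dioph}}

We follow the method of Katok--Spatzier \cite{KaS}. It suffices to treat translations, since $\pi(\exp X)u-u=\int_0^1\pi(\exp\tau X)Xu\,d\tau$. Let $u\in\HH^\infty$ and $f=Lu$. By (\ref{decay}), as distributions,
$$u=-\sum_{n\ge0}\pi(g^n)f=\sum_{n<0}\pi(g^n)f .$$
Split $\g$ into the $\Ad g$-invariant subspaces with eigenvalues of modulus at least $1$ and less than $1$. Choose a basis $\{Z_j\}$ adapted to this splitting. We have $Z_j^k\pi(g^n)=\pi(g^n)(\Ad(g^{-n})Z_j)^k$. The vector $\Ad(g^{-n})Z_j$ grows at most polynomially for $n\ge0$ if $Z_j$ is in the first subspace, and for $n<0$ if it is in the second. On the other hand, $\|\Ad g^n\|$ grows exponentially in $|n|$. Using the appropriate series and (\ref{decay}), we get
$$\|Z_j^ku\|_{-r}\le C_k\|f\|_{k+r}\qquad(k\ge0),$$
where $\|\cdot\|_{-r}$ is the dual norm. The operator $\sum_jZ_j^{2k}$ is elliptic on the compact manifold $M$. Hence $\|u\|_{2k-r}\le C_k\|f\|_{2k+r}$ for every $k$, which gives (\ref{apriori}). \qed

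\subsection{Proof of Lemma \ref{hybrid}}

For $j\in I$, let $e_j$ be a unit lowest weight vector in the discrete series representation $\pi_j$ of weight $4$. Define a function on $G_I$ by
$$\Psi(x)=\prod_{j\in I}\langle\pi_j(x_j)e_j,e_j\rangle .$$
It satisfies $\Psi(1)=1$, $\Theta_j\Psi=4i\Psi$ and $\eta_{j,-}\Psi=0$. On the double coset of $\exp\tau A_j$, the $j$th factor has modulus $(\cosh\tau)^{-4}$, while Haar measure has radial density $\sinh2\tau$. Thus $\Psi$ is integrable, and $|\Psi|$ changes by a bounded factor under bounded right translations. Each derivative of $\Psi$ is bounded by a multiple of $|\Psi|$. So for $\beta\in C_c^\infty(G'/K')$, the series
$$v_\beta(x,x')=\sum_{(\gamma_I,\gamma')\in\Gamma}\Psi(\gamma_Ix)\,\beta(\gamma'x'K')$$
converges absolutely and locally uniformly, together with its derivatives. It defines a smooth function on $M$ with the required transformation properties. Its average is zero because its $\Theta_j$-weight is nonzero.

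It remains to arrange that $v_\beta\neq0$. Since $\Gamma$ is irreducible and $G$ has trivial center, the projection $\Gamma\to G'$ is injective. A nontrivial element of $G'$ fixes a nowhere dense subset of $G'/K'$. By Baire's theorem, some point $x'K'$ has trivial stabilizer in $\Gamma$. Take $0\le\beta\le1$ with $\beta(x'K')=1$, and let the support of $\beta$ shrink to this point. By dominated convergence, $v_\beta(1,x')\to\Psi(1)=1$. \qed

\begin{thebibliography}{99}

\bibitem{Bo} R. Bowen, \emph{Weak mixing and unique ergodicity on homogeneous spaces}, Israel J. Math. 23 (1976), 267--273.

\bibitem{Bu} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990), 779--803.

\bibitem{FF} L. Flaminio and G. Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. 119 (2003), 465--526.

\bibitem{FF2} L. Flaminio and G. Forni, \emph{On the cohomological equation for nilflows}, J. Mod. Dyn. 1 (2007), 37--60.

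\bibitem{FFRH} L. Flaminio, G. Forni and F. Rodriguez Hertz, \emph{Invariant distributions for homogeneous flows and affine transformations}, J. Mod. Dyn. 10 (2016), 33--79; arXiv:1303.7074.

\bibitem{FFT} L. Flaminio, G. Forni and J. Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, Geom. Funct. Anal. 26 (2016), 1359--1448.

\bibitem{KK} A. Katok and A. Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996), 191--210.

\bibitem{KaS} A. Katok and R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994), 131--156.

\bibitem{KeS} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $PSL(2,\R)$}, J. Eur. Math. Soc. 11 (2009), 283--313.

\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999), 451--494.

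\bibitem{Kn} A. Knapp, \emph{Representation Theory of Semisimple Groups}, Princeton University Press, 1986.

\bibitem{M} D. Mieczkowski, \emph{The first cohomology of parabolic actions for some higher-rank abelian groups and representation theory}, J. Mod. Dyn. 1 (2007), 61--92.

\bibitem{N} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959), 572--615.

\bibitem{NS} E. Nelson and W. F. Stinespring, \emph{Representation of elliptic operators in an enveloping algebra}, Amer. J. Math. 81 (1959), 547--560.

\bibitem{R} F. Ram\'irez, \emph{Cocycles over higher-rank abelian actions on quotients of semisimple Lie groups}, J. Mod. Dyn. 3 (2009), 335--357.

\bibitem{SW} E. Stein and G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

\bibitem{T} J. Tanis, \emph{The cohomological equation and invariant distributions for horocycle maps}, Ergodic Theory Dynam. Systems 34 (2014), 299--340.

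\bibitem{TW} J. Tanis and Z. J. Wang, \emph{Cohomological equation and cocycle rigidity of discrete parabolic actions in some higher rank Lie groups}, J. Anal. Math. 142 (2020); arXiv:1809.03021.

\bibitem{W} Z. J. Wang, \emph{Cohomological equation and cocycle rigidity of parabolic actions in some higher-rank Lie groups}, Geom. Funct. Anal. 25 (2015), 1956--2020.

\bibitem{Wi} A. Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque 358 (2013), 75--165.

\end{thebibliography}

\end{document}
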